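# The analyticity threshold for the Landau equation with Coulomb and very soft potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact smoothing effect of the spatially inhomogeneous Landau equation with $-3\le\gamma<-2$. If the initial datum is $O(e^{-\lambda|v|^\beta})$ with $0<\beta\le|\gamma|$, then the solution is of Gevrey class $(\beta+|\gamma|)/(2\beta)$ for as long as it stays regular. No smallness is needed. For $\beta<|\gamma|$ this index is optimal in a strong sense: for generic smooth data, at every positive time, neither the solution nor its mass density has a better index on any open set. For the Coulomb potential, tails $e^{-\lambda|v|^3}$ therefore give analytic smoothing, and no smaller exponent does. In particular, there are global solutions arbitrarily close to the Maxwellian that are nowhere analytic at every positive time.

## 1. Introduction

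We study
$$\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad x,v\in\mathbb R^3,\tag{1.1}$$
with $-3\le\gamma<-2$. The physical Coulomb case is $\gamma=-3$. Writing $\nabla=\nabla_v$,
$$Q(G,F)=\nabla\cdot(A_G\nabla F-b_GF)=A_G:\nabla^2F+c_GF .$$
Here $A_G,b_G,c_G$ are the convolutions in $v$ of $G$ with
$$\mathsf a(z)=|z|^{\gamma}(|z|^2I-z\otimes z),\qquad \mathsf b(z)=-2|z|^\gamma z,\qquad \mathsf c(z)=2(\gamma+3)|z|^\gamma,$$
and $\mathsf c=8\pi\delta_0$ if $\gamma=-3$. The mass density is $\rho=\int F\,dv$.

### Previous results

Cao and Xu [CX] proved that linear Kolmogorov-type equations with analytic coefficients make rough data analytic, as the heat equation does. A main motivation for such results is the conjecture, stated for instance in [CLX], that nonlinear kinetic equations behave in the same way. For the Landau equation the following is known.

* Near the Maxwellian, analytic smoothing holds for $\gamma=0$ (Morimoto–Xu [MX]) and for hard potentials (Cao–Li–Xu [CLX]).
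* For soft potentials and large data, conditional $C^\infty$ smoothing is due to Henderson–Snelson [HS]; see also [HST].
* He–Ji–Li [HJL] proved Gevrey smoothing for local-in-time, large-data solutions of the non-cutoff Boltzmann equation on $\mathbb T^3$ with Gaussian tails. They remark that their result holds for the Landau equation with index $\max\{1,(2-\gamma)/4\}$, and they state the corresponding index for tail exponents $\beta<2$. They say the index "seems to be sharp", on the basis of a formal computation for a spatially homogeneous toy model.
* Cao–Xu–Xu [CXX] proved Gevrey and Gelfand–Shilov estimates near the Maxwellian for $-3<\gamma<0$. Their best index is again $\max\{1,(2-\gamma)/4\}$.

These results give analyticity when $\gamma\ge-2$, and only the index $5/4$ in the Coulomb case. For the inhomogeneous equation with $\gamma<-2$, I know of no earlier analytic smoothing theorem and no earlier counterexample. The toy model concerns estimates that are uniform as $|v|\to\infty$, so it does not address whether solutions are locally analytic.

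### Results

Put $|F|_{n,m}=\max_{|\alpha|\le n}\sup\langle v\rangle^m|\partial^\alpha_{x,v}F|$. Let $\mathcal B$ be the Fréchet space on which all these norms are finite. A *regular datum* is an $F_0\in\mathcal B$ with $F_0\ge0$ and $\inf\rho>0$. A *regular solution* on $[0,T]$ is a solution $F\in C^1([0,T];\mathcal B)$ with $F\ge0$ and $\inf\rho>0$. Periodic solutions are included. Each regular datum has a unique regular solution on a maximal interval $[0,T^*)$ (Lemma 2.2).

A function is of class $G^\sigma$ on an open set if $|\partial^\alpha f|\le L^{|\alpha|+1}|\alpha|!^\sigma$ on each compact subset, for some $L$ depending on the subset. Thus $G^1$ is the analytic class. Set
$$\sigma_*=\frac{\beta+|\gamma|}{2\beta}.$$

**Theorem 1 (smoothing).** *Let $0<\beta\le|\gamma|$.*

*(a) Let $F$ be continuous on $[0,T]\times\mathbb R^6$ with $\langle v\rangle^6F$ bounded, and let $F$ be a regular solution on $[t_1,T]$ for every $t_1>0$. Assume $F(0)\le Ce^{-\lambda_0\langle v\rangle^\beta}$ with $\lambda_0>0$. Then for every $t_1>0$ there are $L,\lambda>0$ such that*
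$$|\partial_{x,v}^\alpha F(t,x,v)|\le L^{|\alpha|+1}|\alpha|!^{\sigma_*}e^{-\lambda\langle v\rangle^\beta}\tag{1.2}$$
*for all $\alpha$ and all $t\in[t_1,T]$.*

*(b) If $F$ is regular on $[0,T]$ and $F(0)$ satisfies an estimate (1.2) with $1$ in place of $\sigma_*$, then so does $F(t)$, uniformly on $[0,T]$.*

In particular, solutions of the Landau–Coulomb equation become analytic in $(x,v)$ if $F(0)\le Ce^{-\lambda_0|v|^3}$. This includes data with compact velocity support.

Now let $0<\beta<|\gamma|$. Let $\mathcal X_\beta$ be the Fréchet space of smooth $g$ with
$$\|g\|_{(k)}=\max_{|\alpha|\le k}\sup e^{k(|x|+|v|)^\beta}|\partial^\alpha g|<\infty\quad\text{for all }k .$$
Let $M=\mu:=(2\pi)^{-3/2}e^{-|v|^2/2}$ if $\beta\le2$, and $M=e^{-|v|^4}$ if $\beta>2$. Let $\mathcal D_\beta$ be the set of regular data in $M+\mathcal X_\beta$. It is relatively open in a closed subset of $M+\mathcal X_\beta$, so it is a Baire space. *Generic* means outside a meagre set. Theorem 1(a) applies to every datum in $\mathcal D_\beta$.

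**Theorem 2 (optimality everywhere and at all times).** *Let $0<\beta<|\gamma|$. For generic $F_0\in\mathcal D_\beta$ the following holds for every $t\in(0,T^*)$ and every $\sigma<\sigma_*$:*

* *$F(t)$ is not of class $G^\sigma$ on any nonempty open subset of $\mathbb R^6$;*
* *$\rho(t)$ is not of class $G^\sigma$ on any nonempty open subset of $\mathbb R^3$.*

*In particular, $F(t)$ and $\rho(t)$ are nowhere analytic.*

**Corollary 3.** *Let $\gamma=-3$. Every neighbourhood of $\mu$ in $\mathcal D_2$ contains data whose solution is global and, at every $t>0$, is of class $G^{5/4}$ and nowhere of class $G^\sigma$ for any $\sigma<5/4$.*

Define $\mathcal D_\beta^{\rm per}$ in the same way on $\mathbb T^3\times\mathbb R^3$, with weights $e^{k|v|^\beta}$.

**Theorem 4 (the torus).** *Let $0<\beta<|\gamma|$. For generic $F_0\in\mathcal D^{\rm per}_\beta$ there are no $t\in(0,T^*)$, $\sigma<\sigma_*$ and $L$ such that $\|\partial_{v_1}^nF(t)\|_{L^\infty}\le L^{n+1}n!^\sigma$ for all $n$.*

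With $\beta=2$, Theorem 4 proves the sharpness predicted in [HJL], for the nonlinear Landau equation with $\gamma<-2$. For $\beta\le2$ the index in Theorem 1 is the one stated in [HJL]. The new results are the range $\beta>2$ of Theorem 1, which reaches analyticity, and all the lower bounds. I do not prove the local statement of Theorem 2 on the torus.

### The mechanism

A particle of speed $R$ feels a radial diffusion of size only $R^\gamma$. A thin sheet of such particles therefore has a very sharp leading edge. At a distance of order $d=R^{(\beta+\gamma)/2}$ ahead of the sheet, its effect on the gas is $O(e^{-\lambda R^\beta})$. Just behind the sheet, the nonlocal collision term leaves a wake of polynomial size among the *slow* particles. A function with a Gevrey bound of index below $\sigma_*$ cannot make this transition. A Baire argument and a pigeonhole argument turn this into a statement about one solution at all times.

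## 2. Preliminaries

The results of this section are of a standard type; compare [DV, G, HST]. Put
$$|\xi|_v^2=\langle v\rangle^\gamma\big(|\xi|^2+|v\times\xi|^2\big),\qquad [g]=\|\langle v\rangle^4g\|_{L^2_v}.$$
Then $\langle v\rangle^{\gamma/2}|\xi|\le|\xi|_v\le\langle v\rangle^{\gamma/2+1}|\xi|\le|\xi|$ and $[g]\le C\sup\langle v\rangle^6|g|$.

**Lemma 2.1.**

*(i) $|A_g\xi\cdot\xi'|\le C[g]\,|\xi|_v|\xi'|_v$.*

*(ii) If $|g|\le K\langle v\rangle^{-6}$, then $|b_g|\le CK\langle v\rangle^{\gamma+1}$ and $|c_g|\le CK\langle v\rangle^\gamma$.*

*(iii) If also $g\ge0$ and $\int g\ge1/K$, then $A_g\xi\cdot\xi\ge C_K^{-1}|\xi|_v^2$.*

*Proof.* We have $A_g\xi\cdot\xi=\int|v-w|^\gamma|(v-w)\times\xi|^2g(w)\,dw$. For (i), Cauchy–Schwarz reduces us to $g\ge0$ and $\xi=\xi'$. The region $|v-w|\ge\langle v\rangle/2$ contributes at most $C|\xi|_v^2\int\langle w\rangle^2g$. On its complement $\langle w\rangle\ge\langle v\rangle/2$, and Cauchy–Schwarz gives $C\langle v\rangle^{\gamma-1/2}[g]|\xi|^2$. The same splitting gives (ii).

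For (iii), a ball $|w|\le r(K)$ carries mass at least $1/(2K)$. Its intersection with the tube $|(v-w)\times\xi|\le\epsilon|\xi|$ carries mass at most $1/(4K)$ if $\epsilon=\epsilon(K)$ is small. On the rest of the ball, $|(v-w)\times\xi|\ge\max\{\epsilon|\xi|,|v\times\xi|-r|\xi|\}$ and $|v-w|^\gamma\ge C_K^{-1}\langle v\rangle^\gamma$. ∎

Since $A_G$ is bounded, the maximum principle for $\partial_t+v\cdot\nabla_x-A_G:\nabla^2$ with $G\ge0$ holds for bounded functions. To see this, subtract $\epsilon e^{Ct}(1+|x|^2+|v|^2)$.

**Lemma 2.2.** *Each regular datum has a unique maximal regular solution. If $T^*<\infty$, then $|F(t)|_{2,6}+1/\inf\rho(t)$ is unbounded. For each $T$, the set $\{T^*>T\}$ is open among regular data, and $F_0\mapsto F\in C([0,T];\mathcal B)$ is continuous on it.*

*Proof.* Let $0\le G\in C([0,T];\mathcal B)$ satisfy $|G|_{2,6}\le K$ and $\int G\,dv\ge1/K$. Consider
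$$(\partial_t+v\cdot\nabla_x)f=Q(G,f),\qquad 0\le f(0)\in\mathcal B .$$
In the variables $(x-tv,v)$, and after conjugation by any $\langle v\rangle^m$, this is a degenerate parabolic equation whose coefficients are bounded with all their spatial derivatives. Such equations are uniquely solvable in $C_b^\infty$ (Oleinik's theorem; see [SV, §3.2]). So there is a unique solution $0\le f\in C^1([0,T];\mathcal B)$.

Apply the maximum principle to $\langle v\rangle^{2m}\sum_{|\alpha|\le n}|\partial^\alpha f|^2$, with $n\ge2$. By Lemma 2.1(iii), its equation contains the good term $-C_K^{-1}\langle v\rangle^{2m}\sum|\nabla\partial^\alpha f|_v^2$. This absorbs the first-order terms produced by the weight. It also absorbs the terms with one derivative on $A_G$, because $|A_{\partial G}:\nabla^2u|\le C_K\sum_i|\nabla\partial_{v_i}u|_v$. We obtain
$$|f(t)|^2_{n,m}\le C_{n}|f(0)|_{n,m}^2+C_{K,n,m}\int_0^t\Big(|f|_{n,m}^2+\sum_{j=3}^n|G|_{j,6}^2|f|_{n+2-j,m}^2\Big)ds.\tag{2.1}$$
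For two such problems with $|f'|_{2,6}\le K$, the maximum principle also gives
$$|(f-f')(t)|_{0,6}\le|(f-f')(0)|_{0,6}+C_K\int_0^t\big(|f-f'|_{0,6}+|G-G'|_{0,6}\big)ds.\tag{2.2}$$
Moreover $|\partial_t\int f\,dv|\le C|f|_{1,6}$.

Iterate $G\mapsto f$, starting from $G=F_0$, with $K$ a large multiple of $|F_0|_{2,6}+1/\inf\rho(0)$. By (2.1) with $(n,m)=(2,6)$, the conditions on $G$ are preserved on a time interval depending only on $K$. Inequality (2.1) is linear in the squared norms of top order. So induction on $n$, first for $m=6$ and then for all $m$, bounds the iterates in every norm on that interval. By (2.2) and interpolation they converge in $\mathcal B$. This gives existence and the continuation criterion, and (2.2) gives uniqueness.

Finally, let $\tilde F_0\to F_0$ and $T<T^*(F_0)$. While $|\tilde F-F|_{2,6}$ stays below a small fixed constant, (2.1) bounds all norms of $\tilde F$. Then (2.2) and interpolation give $\tilde F-F\to0$ in all norms. A continuity argument extends this to $[0,T]$. ∎

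**Lemma 2.3.** *Under the assumptions of Theorem 1(a) there is $\lambda=\lambda(\lambda_0)>0$ such that*
$$|\partial^\alpha F|\le C_\alpha e^{-4\lambda\langle v\rangle^\beta}\quad\text{for all }\alpha\tag{2.3}$$
*on every compact time interval on which $F$ is regular. The constants are uniform for families that are bounded in $C([0,T];\mathcal B)$ and have a uniform initial tail bound.*

*Proof.* Let $\Psi=C\exp\big(Kt-\lambda_0(1-\frac t{2T})\langle v\rangle^\beta\big)$. By Lemma 2.1 and $\beta\le|\gamma|$,
$$|Q(F,\Psi)|\le C\big(1+\langle v\rangle^{\gamma+2\beta-2}\big)\Psi\le C\big(1+\langle v\rangle^{\beta-2}\big)\Psi .$$
So $\Psi$ is a supersolution for large $K$, and $F\le Ce^{-\lambda_0\langle v\rangle^\beta/2}$. Now use $\|\partial^\alpha F\|_{L^\infty}\le C\|F\|_{L^\infty}^{1/2}\|F\|_{C^{2|\alpha|}}^{1/2}$ on unit balls. ∎

## 3. Proof of Theorem 1

We use time-dependent vector fields as in [ChLX, CX], an exponential weight decreasing in time as in [HJL], and a transported spatial weight as in [L]. The additional ingredient is a velocity weight that depends on the number of derivatives.

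In case (a), move the time origin to $t_1/2$. In both cases we may then assume that $F$ is regular and satisfies (2.3) on $[0,T]$.

### Weights

Let $e_n(s)=\sum_{j=0}^ns^j/j!$. For $z\in\mathbb R^3$ and $n\ge0$ put
$$W_{n,z}=\langle x-z-tv\rangle^{-2}\,e^{(3-t/T)\lambda\langle v\rangle^\beta}\;e_n\big(\lambda\langle v\rangle^\beta/\sigma_*\big)^{1-\sigma_*}.$$
For $s\ge0$ we have $1\le e_{n-1}\le e_n\le e^s$, $\ e_n'\le e_n$ and $se_{n-1}\le ne_n$. Also $\beta(\sigma_*-1)=-(\beta+\gamma)/2$. Hence $W_{n,z}$ is nonincreasing in $n$, and
$$e^{\lambda\langle v\rangle^\beta}\le\langle x-z-tv\rangle^2W_{n,z}\le e^{3\lambda\langle v\rangle^\beta},\tag{3.1}$$
$$(\partial_t+v\cdot\nabla_x)\log W_{n,z}=-\tfrac\lambda T\langle v\rangle^\beta,\qquad|\nabla\log W_{n,z}|_v^2\le C\big(1+\langle v\rangle^{\beta-2}\big),\tag{3.2}$$
$$W_{n,z}\le Cn^{\sigma_*-1}\langle v\rangle^{(\beta+\gamma)/2}W_{n-1,z}.\tag{3.3}$$
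Throughout this section, constants are independent of $n$ and $z$.

### Estimates at fixed $(t,x)$

Write $W=W_{n,z}$ and $|u|_*^2=\int W^2(|\nabla u|_v^2+\langle v\rangle^\beta u^2)\,dv$. We claim that
$$\Big|\int Q(g,f)\,uW^2dv\Big|\le C[g]\,|f|_*|u|_* .\tag{3.4}$$
The integral equals $-\int(A_g\nabla f-b_gf)\cdot\nabla(uW^2)$. By (3.2), $\|W^{-1}|\nabla(uW^2)|_v\|_{L^2}\le C|u|_*$. Lemma 2.1(i) handles the term with $A_g$, so it remains to show
$$\|\langle v\rangle^{-\gamma/2}b_gWf\|_{L^2}\le C[g]\,|f|_* .$$
Split $b_g=b^{\rm far}+b^{\rm near}$ according to whether $|v-w|>1$. We have $|b^{\rm far}|\le C[g]\langle v\rangle^{\gamma+1}$, which suffices since $\gamma/2+1<0$. As $|z|^{\gamma+1}1_{|z|\le1}\in L^{6/5}$, Young's inequality gives $\|\langle v\rangle^{-\gamma}b^{\rm near}\|_{L^3}\le C[g]$. Sobolev's inequality and (3.2) give $\|\langle v\rangle^{\gamma/2}Wf\|_{L^6}\le C|f|_*$. Hölder's inequality completes the proof of (3.4).

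By Lemma 2.1(ii), $|b_F\cdot\xi|\le C|\xi|_v$. The same integration by parts and Lemma 2.1(iii) therefore give
$$\int Q(F,u)\,uW^2dv\le-\frac1C\int W^2|\nabla u|_v^2\,dv+C\int W^2\big(1+\langle v\rangle^{\beta-2}\big)u^2dv.\tag{3.5}$$

### The linearized equation

For a small constant $\eta>0$, fixed below, define
$$(f,u)_{n,z}=\sum_{|\alpha|\le2}\eta^{2|\alpha|}\iint W_{n,z}^2\,\partial_x^\alpha f\,\partial_x^\alpha u\,dx\,dv,\qquad E_{n,z}(u)^2=(u,u)_{n,z},$$
$$D_{n,z}(u)^2=\sum_{|\alpha|\le2}\eta^{2|\alpha|}\int|\partial_x^\alpha u|_*^2\,dx,\qquad\|u\|_n^2=\sup_z\Big(\sup_tE_{n,z}(u)^2+\int_0^TD_{n,z}(u)^2dt\Big).$$
These quantities are finite for all derivatives of $F$, by (2.3) and (3.1).

On a unit cube $\Omega\subset\mathbb R^3_x$, the norms $|\cdot|_*$ at different points $x$ are uniformly equivalent. By (3.1), with $z'$ the centre of $\Omega$, the $H^2(\Omega;[\cdot])$ norm of $g$ is at most $CE_{j,z'}(g)$ for every $j$. Use Leibniz's rule, (3.4), and the Hilbert-valued embeddings $H^2(\Omega)\subset L^\infty$ and $H^1(\Omega)\subset L^4$. Summing over cubes gives
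$$|(Q(g,f),u)_{n,z}|\le C\sup_{z'}E_{j,z'}(g)\;D_{n,z}(f)\,D_{n,z}(u)\qquad\text{for all }j.\tag{3.6}$$
By (3.3),
$$|(\partial_{v_i}f,u)_{n,z}|\le Cn^{\sigma_*-1}D_{n-1,z}(f)\,D_{n,z}(u).\tag{3.7}$$

Suppose that $u$ satisfies bounds of the form (2.3) and
$$(\partial_t+v\cdot\nabla_x)u=Q(F,u)+Q(u,F)+S,\qquad|(S,u)_{n,z}|\le s_z(t)D_{n,z}(u).$$
Differentiate $E_{n,z}(u)^2$ in time. There are three kinds of terms besides $S$.

* By (3.2) and (3.5), the weight and the terms $Q(F,\partial_x^\alpha u)$ contribute at most $-C^{-1}D_{n,z}^2+CE_{n,z}^2$, with $C$ independent of $\eta$.
* By (3.4), the terms $Q(\partial_x^{\alpha'}F,\partial_x^{\alpha-\alpha'}u)$ with $\alpha'\ne0$ contribute at most $C\eta D_{n,z}^2$. Fix $\eta$ so that they are absorbed.
* By (3.6), $Q(u,F)$ contributes at most $C\sup_{z'}E_{n,z'}(u)\,D_{n,z}(u)$.

Integrate in time, take the supremum over $z$, and apply Gronwall's lemma:
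$$\|u\|_n\le C\sup_zE_{n,z}(u)|_{t=0}+C\sup_z\|s_z\|_{L^2(0,T)} .\tag{3.8}$$

### The induction

Let $p$ range over a bounded subset of $C^2([0,T];\mathbb R^3)$. Put $Z=p(t)\cdot\nabla_x+p'(t)\cdot\nabla_v$ and $F_n=Z^nF$. The field $Z$ obeys Leibniz's rule on $Q$, and $[\partial_t+v\cdot\nabla_x,Z]=p''\cdot\nabla_v$. So for $n\ge1$, $u=F_n$ solves the linearized equation with
$$S=n\,p''\cdot\nabla_vF_{n-1}+\sum_{j=1}^{n-1}\binom njQ(F_j,F_{n-j}).$$
Let $I_n=\sup_zE_{n,z}(F_n)|_{t=0}$. By (3.6)–(3.8) and $D_{n,z}\le D_{n-j,z}$,
$$\|F_n\|_n\le C\Big(I_n+\|p''\|_\infty n^{\sigma_*}\|F_{n-1}\|_{n-1}+\sum_{j=1}^{n-1}\binom nj\|F_j\|_j\|F_{n-j}\|_{n-j}\Big).$$

In case (a), take $p(0)=p'(0)=0$, so that $I_n=0$, and put $\sigma=\sigma_*$. In case (b), take $p''=0$ and put $\sigma=1$. Then $I_n\le C_1^nn!$, provided $\lambda$ was chosen small enough. In both cases $y_n=\|F_n\|_n/n!^\sigma$ satisfies
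$$y_n\le C\Big(C_1^n+y_{n-1}+\sum_{j=1}^{n-1}y_jy_{n-j}\Big).$$
Since $\sum_jj^{-2}(n-j)^{-2}\le Cn^{-2}$, induction gives $y_n\le\vartheta K^n/n^2$ for $n\ge1$, with $\vartheta$ small and then $K$ large.

Fix $t\in(0,T]$ in case (a), or $t\in[0,T]$ in case (b). Every unit vector $e\in\mathbb R^6$ equals $(p(t),p'(t))$ for an admissible polynomial $p$, cubic in case (a) and affine in case (b). These polynomials are uniformly bounded, provided $t$ stays away from $0$ in case (a). Hence
$$E_{n,z}\big((e\cdot\nabla_{x,v})^nF(t)\big)\le K^{n+1}n!^\sigma\quad\text{for all }|e|=1 .$$
Polarization gives the same bound for every mixed derivative of order $n$, at the cost of a factor $n^n/n!\le 3^n$. Finally use (3.1) and Sobolev's embedding on the unit ball around $(x,v)$, with $z=x-tv$. This proves both parts of Theorem 1, with decay rate $\lambda/2$. ∎

## 4. Fast beams

From now on $0<\beta<|\gamma|$. For large $R$ put
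$$N=R^\beta,\qquad d=R^{(\beta+\gamma)/2}=N^{1-\sigma_*},\qquad\omega=R^{(\gamma+2)/4}.$$
Both $d$ and $\omega$ tend to $0$. Fix $0\le\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$, and put $\chi_r(s)=\chi(s/r)/r$. Write $x'=(x_2,x_3)$ and $v'=(v_2,v_3)$. For $y\in\mathbb R$ and $\theta\in C_c^\infty(\mathbb R^2)$ define
$$B^{\theta,y}(x,v)=\theta(x')\,\chi_d(x_1-y)\,\chi_d(v_1-R)\,\chi_\omega(v_2)\,\chi_\omega(v_3).$$
Let $B(t,x,v)=B^{\theta,y}(x-tv,v)$ and $X(t)=y+Rt$. Since $\omega^2/R\le d$, on the support of $B(t)$ we have
$$|v|\le R+3d,\qquad|x_1-X(t)|\le(1+T)d\qquad(0\le t\le T).\tag{4.1}$$

**Proposition 4.1.** *Let $\tilde F,F$ be regular solutions on $[0,T]$ that satisfy (2.3) with constants independent of $R$. Suppose that $h=(\tilde F-F)/m$, for some $m>0$, has initial value $B^{\theta,y}$. Then there is $C_0\ge1+T$ such that, as $R\to\infty$:*

*(i) $\|h(t)-B(t)\|_{L^1(\mathbb R^6)}=o(1)$.*

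*(ii) (The front.)*
$$\iint_{x_1\ge X(t)+C_0d}|h(t)|\,dx\,dv\le Ce^{-\lambda N}.$$

*(iii) (The wake.) Fix $t_1>0$. For $t\in[t_1,T]$, $\zeta\in C_c^\infty(\mathbb R^5)$ and $x_*=X(t)-(C_0+1)d$,*
$$\iint h(t)\,\chi_d(x_1-x_*)\,\zeta(x',v)\,dx\,dv=R^{\gamma+1}\Big(\iint\theta\,\zeta\,\Delta_{v'}F(t,X(t),x',v)\,dx'dv+o(1)\Big).$$

*The estimates are uniform in $t,y,m,\tilde F,F$. They are also uniform for $\theta,\zeta$ bounded in $C^2$ and supported in fixed compact sets.*

*Proof.* **Step 1: weighted $L^1$ estimates.** The function $h$ solves
$$(\partial_t+v\cdot\nabla_x)h=Q(\tilde F,h)+Q(h,F).$$
Put $\mathcal L=\partial_t+v\cdot\nabla_x+A_{\tilde F}:\nabla^2+2b_{\tilde F}\cdot\nabla$. For $\varphi\ge0$, Kato's inequality gives
$$\frac d{dt}\iint|h|\varphi\le\iint|h|\,\mathcal L\varphi+\iint|Q(h,F)|\varphi .\tag{4.2}$$
With $\mathsf k=|\mathsf a|+\mathsf c$ we have
$$|Q(h,F)|\le Ce^{-4\lambda\langle v\rangle^\beta}\,\mathsf k*|h|,\qquad\mathsf k*e^{-\lambda\langle\cdot\rangle^\beta}\le C\langle\cdot\rangle^{\gamma+2}.$$
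In particular,
$$\|Q(h,F)\|_{L^1}\le C\|\langle v\rangle^{\gamma+2}h\|_{L^1}.\tag{4.3}$$
Call $\varphi$ *admissible* if
$$\mathcal L\varphi\le C\varphi\quad\text{and}\quad\langle w\rangle^{\gamma+2}\varphi(t,x,v)\le Ce^{\lambda\langle v\rangle^\beta}\varphi(t,x,w)\ \text{ for all }v,w .$$
For such $\varphi$, the right side of (4.2) is at most $C\iint|h|\varphi$. Hence
$$\iint|h(t)|\varphi(t)\le C\iint|h(0)|\varphi(0).\tag{4.4}$$

To justify the integrations, first take $\varphi=\langle v\rangle^4\langle\epsilon(x-tv)\rangle^{-4}$. This weight is integrable against $|h|$ and is admissible uniformly in $\epsilon\le1$. Letting $\epsilon\to0$ gives $h\in L^\infty_tL^1_{x,v}$. For the bounded weights used below, multiply by $\langle\epsilon(x-tv)\rangle^{-4}$ and let $\epsilon\to0$.

The weight $\langle v\rangle^{\gamma+2}$ is admissible, so
$$\|\langle v\rangle^{\gamma+2}h(t)\|_{L^1}\le CR^{\gamma+2}.\tag{4.5}$$

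**Step 2: proof of (i).** Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis. On the support of $B$ we have $|\mathbf e_1|_v\le CR^{\gamma/2}$ and $|\mathbf e_2|_v,|\mathbf e_3|_v\le CR^{\gamma/2+1}$. In $L^1$, a derivative of $B$ in $v_1$ costs $C/d$, and a derivative in $v'$ costs $C/\omega$. By Lemma 2.1,
$$\|Q(\tilde F,B)\|_{L^1}\le C\big(R^{\gamma/2}/d+R^{\gamma/2+1}/\omega\big)^2+CR^\gamma=C\big(R^{-\beta/2}+\omega\big)^2+CR^\gamma .$$
Also $\|Q(B,F)\|_{L^1}\le CR^{\gamma+2}$. The difference $h-B$ vanishes initially and solves the equation for $h$ with the additional source $Q(\tilde F,B)+Q(B,F)$. This source is $o(1)$ in $L^1$, so Step 1 with $\varphi=1$ gives (i).

**Step 3: proof of (ii).** Mollify $r\mapsto\max\{r,R+4d\}$ with a nonnegative even kernel supported in $(-d,d)$, and evaluate at $r=|v|$. This gives a smooth radial function $P$ with
$$P(v)\ge\max\{|v|,R+4d\},\qquad P(v)=R+4d\ \text{ for }|v|\le R+3d .$$
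Its radial derivatives satisfy $|P'|\le1$ and $|P''|\le C/d$. Since $\nabla P$ is radial and supported in $|v|\ge R$, Lemma 2.1 gives
$$A_{\tilde F}\nabla P\cdot\nabla P\le CR^\gamma,\qquad|A_{\tilde F}:\nabla^2P|+|b_{\tilde F}\cdot\nabla P|\le C\big(R^\gamma/d+R^{\gamma+1}\big).$$
Put $\kappa=N/d$. Then $\kappa^2R^\gamma=N$, $\ \kappa R^\gamma/d=1$ and $\kappa R^{\gamma+1}\le N$. Define
$$\psi=\kappa\big[x_1-y-d+(T-t)P(v)-T(R+4d)\big]-\Lambda_0Nt,\qquad\Phi(s)=1+\frac1{e^{-s}+e^{-\lambda N}} .$$
We have $\Phi'>0$ and $\Phi''\le\Phi'$. Therefore
$$\mathcal L\,\Phi(\psi)\le\Phi'(\psi)\big[\kappa(v_1-P)-\Lambda_0N+CN\big]\le0$$
for a large fixed $\Lambda_0$.

The weight $\varphi=\Phi(\psi)$ also satisfies the second admissibility condition. If $|v|\le R$, then $\varphi(t,x,v)=\min_w\varphi(t,x,w)$. If $|v|\ge R$, then $\varphi(t,x,v)\le2e^{\lambda N}\le2e^{\lambda\langle v\rangle^\beta}$, while $\varphi\ge1$ everywhere.

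On the support of $h(0)$ we have $\psi\le0$, so $\varphi\le2$. Put $C_0=1+4T+\Lambda_0T+\lambda$. Where $x_1\ge X(t)+C_0d$ we have $\psi\ge\lambda N$, so $\varphi\ge e^{\lambda N}/2$. Now (4.4) gives (ii).

**Step 4: slow particles near the front.** Fix $t\in[t_1,T]$. Put $K=4C_0+6$ and $\tau=Kd/R$, and let $\Sigma=\{|x_1-x_*|\le d,\ |v|\le R/4\}$. We claim that
$$\iint_\Sigma|h(s)|\,dx\,dv\le CdR^{\gamma+1}\qquad(t-\tau\le s\le t).\tag{4.6}$$
Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $0\le\tilde\chi\le1$ be a cutoff equal to $1$ on $|v|\le1/4$ and supported in $|v|\le1/2$. Take
$$\varphi(s,x,v)=\Theta\Big(\frac{x_1-x_*+2d+R(t-s)/2}{d}\Big)\,\tilde\chi(v/R).$$
Then $\varphi=1$ on $\Sigma$ for $s\le t$. The transport part of $\mathcal L\varphi$ is nonpositive because $v_1\le R/2$ on the support. Hence $\mathcal L\varphi\le C\langle v\rangle^{\gamma+2}$.

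By the choice of $K$, $\varphi(t-\tau)$ is supported in $x_1\ge X(t-\tau)+C_0d$. So (4.2), (4.3), (4.5) and (ii) bound the left side of (4.6) by $Ce^{-\lambda N}+C\tau R^{\gamma+2}$. This proves (4.6).

**Step 5: proof of (iii).** Test the equation for $h$ against $\phi=\chi_d(x_1-x_*)\zeta(x',v)$:
$$\iint h(t)\phi=\iint h(t-\tau)\phi+\int_{t-\tau}^t\!\iint h\,\mathcal L\phi+\int_{t-\tau}^t\!\iint Q(h,F)\phi .$$
The first term on the right is $O(d^{-1}e^{-\lambda N})$ by (ii). Since $|\mathcal L\phi|\le Cd^{-2}1_\Sigma$, the second is $O(R^\gamma)$ by (4.6). The third equals
$$\int_{t-\tau}^t\!\iint\chi_d(x_1-x_*)\,h(s,x,w)\,k(s,x,w)\,dx\,dw\,ds,$$
where
$$k(s,x,w)=\int\big[\mathsf a(v-w):\nabla^2F(s,x,v)+\mathsf c(v-w)F(s,x,v)\big]\zeta(x',v)\,dv .$$
Note that $|k|\le C\langle w\rangle^{\gamma+2}$ and $\tau/d=K/R$.

By (4.6), the region $|w|\le R/4$ contributes $O(dR^\gamma)$. In the region $|w|>R/4$, (i) lets us replace $h$ by $B$ with an error $o(R^{\gamma+1})$.

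For $w$ in the velocity support of $B$ and $v$ bounded,
$$\mathsf a(v-w)=R^{\gamma+2}\big(I-\mathbf e_1\otimes\mathbf e_1+O(1/R)\big),\qquad\mathsf c(v-w)=O(R^\gamma).$$
Also $\nabla^2F$ is uniformly Lipschitz in $(s,x)$, by (2.3) and the equation. So on the remaining domain of integration,
$$k=R^{\gamma+2}\big(k_0(x')+o(1)\big),\qquad k_0(x')=\int\zeta(x',v)\,\Delta_{v'}F(t,X(t),x',v)\,dv,$$
and $\theta(x'-sw')=\theta(x')+O(\omega)$.

Finally, let $|x_1-x_*|\le d$ and $|w_1-R|\le d$. The quantity $x_1-y-sw_1$ is at most $(T-C_0)d\le-d$ at $s=t$. It is at least $(K-C_0-2-T)d\ge d$ at $s=t-\tau$. Therefore
$$\int_{t-\tau}^t\chi_d(x_1-y-sw_1)\,ds=\frac1{w_1}=\frac{1+o(1)}R .$$
So the third term equals $R^{\gamma+1}(\int\theta k_0\,dx'+o(1))$, which proves (iii). ∎

## 5. Proof of optimality

### Two lemmas

The first lemma is a Gevrey version of the classical propagation of smallness by polynomial approximation.

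**Lemma 5.1.** *Fix $1\le\sigma<\sigma_*$ and $K,L,\Lambda,\nu>0$. Let $J$ be an interval of length $Kd$, and let $J'\subset J$ be an interval of length $d$. Suppose $H=H_1+H_2$ on $J$, with*
$$|H_1^{(n)}|\le e^{\Lambda N}L^{n+1}n!^\sigma\ \text{ for all }n,\qquad|H_2|\le e^{-\nu N},\qquad\int_{J'}|H|\le e^{-\nu N}.$$
*Then $\sup_J|H|\le e^{-\nu N/2}$ for all large $R$.*

*Proof.* Let $n=\lceil\epsilon N\rceil$, with $\epsilon>0$ fixed below. Let $q$ be the Taylor polynomial of $H_1$ of degree $n-1$ at the centre of $J$. Since $d=N^{1-\sigma_*}$, on $J$ we have
$$|H_1-q|\le Le^{\Lambda N}\big(LKd\,n^{\sigma-1}\big)^n\le Le^{\Lambda N}\big(CN^{\sigma-\sigma_*}\big)^{n}\le e^{-\nu N}$$
for large $R$. Hence $\int_{J'}|q|\le3e^{-\nu N}$. Expanding $q$ in the Legendre polynomials of $J'$ gives $\sup_J|q|\le C_K^n\,d^{-1}\int_{J'}|q|$. Choose $\epsilon$ so that $C_K^\epsilon\le e^{\nu/4}$. ∎

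**Lemma 5.2.** *The data satisfying the hypothesis of Theorem 1(b) are dense in $\mathcal D_\beta$ and in $\mathcal D_\beta^{\rm per}$.*

*Proof.* Let $M+g\in\mathcal D_\beta$. Multiplying $g$ by $1-\epsilon$ and by a cutoff at a large scale, we may assume that $g\in C_c^\infty$ and $M+g\ge\epsilon M$.

Let $g_r$ be the convolution of $g$ on $\mathbb R^6$ with the probability density proportional to $e^{-|z/r|^4}$. As $r\to0$,
$$\sup_ze^{|z|^4}|\partial^\alpha(g_r-g)(z)|\to0\quad\text{for each }\alpha .$$
So $g_r\to g$ in $\mathcal X_\beta$, and $M+g_r\ge\epsilon M/2$ for small $r$.

Both $M$ and $g_r$ are entire. On the strip $|\operatorname{Im}z|\le1$ they are $O(e^{-\lambda_0|\operatorname{Re}v|^\beta})$ for some $\lambda_0>0$. Cauchy's estimates give the required bounds. The periodic case is the same, with a cutoff in $v$ and the weight $e^{|v|^4}$. ∎

### Proof of Theorem 2

Fix a ball $U\subset\mathbb R^6$, times $0<t_1<T$, an index $\sigma\in[1,\sigma_*)$ and a constant $L$. Let $\mathcal E$ be the set of $F_0\in\mathcal D_\beta$ with $T^*>T$ such that, for **some** $t\in[t_1,T]$,
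$$\sup_U|\partial_{x_1}^nF(t)|\le L^{n+1}n!^\sigma\quad\text{for all }n.\tag{5.1}$$
The data for which the first conclusion fails lie in a countable union of such sets. So it suffices to show that $\mathcal E$ is nowhere dense. By Lemma 2.2, $\mathcal E$ is relatively closed in the open set $\{T^*>T\}$. Suppose, for contradiction, that $\mathcal E$ contains a nonempty open set $\mathcal O$.

**Step 1: an analytic reference solution.** By Lemma 5.2 and Theorem 1(b), some $F_0^\flat\in\mathcal O$ has a solution $F^\flat$ that is analytic on $\mathbb R^6$ for each $t\le T$.

The function $\Delta_{v'}F^\flat(t)$ cannot vanish identically on $U$. Otherwise it would vanish everywhere, and $F^\flat(t)$ would be harmonic and decaying in $v'$, hence zero. By compactness of $[t_1,T]$, there are $c_1>0$ and finitely many cubes $I\times V\subset U$, with $I\subset\mathbb R_{x_1}$ and $V\subset\mathbb R^5_{x',v}$, with the following property. On every sufficiently short subinterval of $[t_1,T]$, one of these cubes satisfies $|\Delta_{v'}F^\flat|\ge c_1$ throughout.

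**Step 2: many beams.** Choose $0\le\theta_1,\theta_2\in C_c^\infty(\mathbb R^2)$ with $\theta_1=1$ and $\theta_2=x_2+\text{const}$ on the $x'$-projection of $U$. Let $Y=d\mathbb Z\cap[-2RT,2RT]$ and $\delta=e^{-\Lambda N}$. For $\varepsilon\in[0,1]^{Y\times\{1,2\}}$ put
$$F_0^\varepsilon=F_0^\flat+\delta\sum_{y\in Y}\sum_{i=1}^2\varepsilon_{y,i}\,B^{\theta_i,y}.$$
For large $R$ we have
$$\|F_0^\varepsilon-F_0^\flat\|_{(k)}\le\delta R^{C_k}e^{k(2T+2)^\beta N}.$$
The set $\mathcal O$ contains a ball of $\mathcal D_\beta$ around $F_0^\flat$ for one of these norms. So we can fix $\Lambda$ such that all $F_0^\varepsilon$ lie in $\mathcal O$ for large $R$.

Moreover $F_0^\varepsilon\to F_0^\flat$ in $\mathcal B$, uniformly in $\varepsilon$, with a uniform tail bound. By Lemmas 2.2 and 2.3, $F^\varepsilon\to F^\flat$ in $C([0,T];\mathcal B)$ uniformly in $\varepsilon$, and (2.3) holds uniformly.

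**Step 3: pigeonholing the time.** Each $F^\varepsilon$ satisfies (5.1) at some time, which depends on $\varepsilon$. Cover $[t_1,T]$ by at most $2T\delta^{-4}$ closed subintervals of length at most $\delta^4$. For each subinterval, the set of $\varepsilon$ for which (5.1) holds at some time in it is compact. For one subinterval, call it $\mathcal T$, this set has measure at least $\delta^4/(2T)$.

Choose the cube $I\times V$ of Step 1 that corresponds to $\mathcal T$. Choose $y\in Y$ such that $X(t)=y+Rt$ is within $2d$ of the centre of $I$ for all $t\in\mathcal T$.

By Fubini's theorem, some slice of the parameter set in the two coordinates $(\varepsilon_{y,1},\varepsilon_{y,2})$ has area at least $\delta^4/(2T)$. So there are $\varepsilon,\varepsilon'$, differing only in these two coordinates, and $t,t'\in\mathcal T$, such that $F^\varepsilon(t)$ and $F^{\varepsilon'}(t')$ satisfy (5.1) and
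$$m:=\delta\,|\varepsilon-\varepsilon'|_\infty\ge\delta^3/\sqrt{2T}.$$
The use of two profiles $\theta_1,\theta_2$ is what makes $m$ much larger than $|t-t'|$.

**Step 4: the contradiction.** Put $h=(F^\varepsilon-F^{\varepsilon'})/m$. Its initial value is $B^{\theta,y}$, where $\theta=a_1\theta_1+a_2\theta_2$ and $\max|a_i|=1$. For each of the finitely many cubes fix a nonzero $0\le\zeta_0\in C_c^\infty(V)$. Put $\zeta=\theta\zeta_0$ and
$$H(x_1)=\iint h(t,x_1,x',v)\,\zeta(x',v)\,dx'dv .$$
The functions $\theta_1,\theta_2$ are linearly independent on every open subset of the projection of $U$. So $\iint\theta^2\zeta_0$ is bounded below, uniformly in $(a_1,a_2)$. On the cube, $\Delta_{v'}F^{\varepsilon'}(t)$ has constant sign and modulus at least $c_1/2$. Proposition 4.1(iii) therefore gives
$$\sup_{|x_1-x_*|\le d}|H|\ge C^{-1}R^{\gamma+1}.\tag{5.2}$$

On the other hand, split $H=H_1+H_2$ according to
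$$h(t)=\frac{F^\varepsilon(t)-F^{\varepsilon'}(t')}m+\frac{F^{\varepsilon'}(t')-F^{\varepsilon'}(t)}m .$$
By (5.1), $|H_1^{(n)}|\le C\delta^{-3}L^{n+1}n!^\sigma$ on $I$. Since $\partial_tF^{\varepsilon'}$ is uniformly bounded, $|H_2|\le C\delta^4/m\le C\delta$. By Proposition 4.1(ii), $\int_{J'}|H|\le Ce^{-\lambda N}$ for $J'=X(t)+[C_0d,(C_0+1)d]$.

Apply Lemma 5.1 on $J=\{|x_1-X(t)|\le(C_0+2)d\}\subset I$, with $\nu=\frac12\min\{\lambda,\Lambda\}$ and with $4\Lambda$ in place of $\Lambda$. It gives $\sup_J|H|\le e^{-\nu R^\beta/2}$. This contradicts (5.2) for large $R$, so $\mathcal E$ is nowhere dense.

**The density.** Repeat the argument with $\rho$ in place of $F$ in (5.1), and with $U\subset\mathbb R^3$. Step 1 is not needed: take any $F_0^\flat\in\mathcal O$ and any cube $I\times V\subset U$. Take $\zeta=\theta(x')\zeta_0(x')$, independent of $v$. By (4.1) and Proposition 4.1(i),
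$$\int_JH\,dx_1=\int\theta^2\zeta_0\,dx'+o(1).$$
This replaces (5.2), and the rest of the argument is unchanged. ∎

### Proof of Corollary 3

We use the theorem of Hsiao and Yu [HY], which is the whole-space version of Guo's theorem [G] and includes $\gamma=-3$. It states that if $F_0=\mu+\sqrt\mu f_0\ge0$, and $f_0$ is small in a polynomially weighted Sobolev norm of sufficiently high order, then there is a global nonnegative classical solution $\mu+\sqrt\mu f$, and $f(t)$ stays small in that norm.

This applies throughout a neighbourhood of $\mu$ in $\mathcal D_2$. By Sobolev's embedding, these solutions have $|F(t)|_{2,6}\le C$ and $\rho\ge1/2$. By (2.2) they coincide with the regular solutions, so $T^*=\infty$ by Lemma 2.2. Generic data are dense, so Theorems 1 and 2 with $\beta=2$ give the claim. ∎

### Proof of Theorem 4

Normalize $|\mathbb T^3|=1$. Define $\mathcal E\subset\mathcal D_\beta^{\rm per}$ as before, with the bound in Theorem 4 in place of (5.1). Suppose that $\mathcal E$ contains a nonempty open set $\mathcal O$. Choose $F_0^\flat\in\mathcal O$ by Lemma 5.2. By Theorem 1(b), $F^\flat$ satisfies a uniform analytic bound on all of $[0,T]$.

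Let $B=\chi_d(v_1-R)\chi_\omega(v_2)\chi_\omega(v_3)$ and $\delta=e^{-\Lambda N}$. For a large fixed $\Lambda$ and all large $R$, the datum $F_0^\flat+\delta B$ lies in $\mathcal O$. Its solution $\tilde F$ therefore satisfies the Gevrey bound at some time $t$. Put $h=(\tilde F-F^\flat)/\delta$.

Steps 1–3 of the proof of Proposition 4.1 apply on the torus, with
$$\psi=\kappa\big(P(v)-R-4d\big)-\Lambda_0Nt .$$
They give $\|h(t)-B\|_{L^1}=o(1)$ and $\iint_{v_1\ge R+Cd}|h(t)|\le Ce^{-\lambda N}$. Hence
$$H(v_1)=\int_{\mathbb T^3}\int_{|v'|\le1}h(t)\,dv'dx$$
satisfies $\int_{R-d}^{R+d}H=1+o(1)$ and $\int_{R+Cd}^{\infty}|H|\le Ce^{-\lambda N}$. It also satisfies $|H^{(n)}|\le\delta^{-1}L_1^{n+1}n!^\sigma$, with $L_1$ independent of $R$. This contradicts Lemma 5.1. ∎
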